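\documentclass[12pt]{article}

\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\push}{\rightsquigarrow}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\intc}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title{On the existence of a proper minimal surface in every Riemannian three-manifold.\thanks{2020 Mathematics Subject Classification: Primary 53A10; Secondary 53C42, 49Q05.\newline
Key words and phrases: Minimal surfaces, proper immersions.}}
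\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Every closed Riemannian three-manifold contains a closed embedded minimal surface, by the min-max theory of Almgren and Pitts \cite{pitts}. In an open manifold the natural global objects are the proper minimal surfaces, and they are harder to find. The solutions of variational problems on larger and larger domains may drift to infinity, or pile up with unbounded area in a compact set.

The known existence theorems therefore assume something about the ambient geometry. They cover, for example, hyperbolic space and most of its quotients (Anderson \cite{anderson}; Collin, Hauswirth, Mazet and Rosenberg \cite{chmr}; Coskunuzer \cite{cosk}), complete manifolds of finite volume (Chambers and Liokumovich \cite{cl}) and asymptotically flat manifolds (Chodosh and Ketover \cite{ck}; Mazet and Rosenberg \cite{mr}). Montezuma \cite{monte} treated manifolds with a mean concave region, under a condition at infinity.

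For a general complete manifold, Gromov \cite{gromov} and Song \cite{song} obtained an alternative: either there is a complete minimal surface of finite area, or every compact region has a (possibly singular) mean convex foliation. The second case gives no minimal surface, and it leaves the basic problem open.

\begin{question}
Does every complete Riemannian three-manifold contain a properly immersed minimal surface?
\end{question}

We show that the answer is yes, and that completeness is not needed.

\begin{theorem}\label{main}
Every smooth Riemannian three-manifold without boundary contains a properly immersed minimal surface without boundary. The surface can be chosen to be either embedded or conformally equivalent to the unit disk $\dd$.
\end{theorem}

The surface is complete whenever the manifold is. The disks in the theorem are relatives of the proper minimal disk in $\R^3$ with which Morales \cite{morales} disproved a conjecture of Meeks and Sullivan. His result has been extended in Euclidean space to all conformal types \cite{al}, to minimally convex domains \cite{adfl} and to surfaces with symmetries \cite{af26}. Our point is that, in an arbitrary manifold, such disks abound as soon as the variational methods have nothing to start from.

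\begin{theorem}\label{disks}
Let $M$ be a connected noncompact Riemannian three-manifold. Suppose that:
\begin{enumerate}[({H}1)]
\item no nonempty compact domain of $M$ has strictly mean concave boundary;
\item $M$ contains no properly embedded stable minimal surface.
\end{enumerate}
Then every conformal minimal immersion $\overline\dd\to M$ is the limit, uniformly on compact subsets of $\dd$, of proper conformal minimal immersions $\dd\to M$.
\end{theorem}

\begin{corollary}\label{ricci}
Every complete noncompact three-manifold of positive Ricci curvature contains a proper minimal surface with the conformal type of a disk.
\end{corollary}

As in \cite{morales}, the proper disk is a limit of compact minimal disks whose boundaries are pushed outwards, one step at a time. The main difficulty is that $M$ offers no convex function to say what ``outwards'' means. We replace it by an increasing sequence of mean convex domains, possibly noncompact, which is maximal in a suitable sense (Lemma \ref{exhaustion}). Maximality is what allows the boundary to leave each domain without falling back into the previous one.

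Several of our tools are borrowed. Barriers and one-sided minimization come from White \cite{white00,white16}, and the use of prescribed mean curvature from Gromov \cite{gromov}. Pushing a boundary along small disks is the Riemann--Hilbert method of Alarc\'on and Forstneri\v c \cite{af15}, as used in \cite{adfl}, and our way of crossing a critical point is modelled on \cite{forst}. The Euclidean Riemann--Hilbert method rests on the Weierstrass representation. We replace this by a formal expansion and an estimate of Carleman--H\"ormander type \cite{horm}.

We do not know whether the surface in Theorem \ref{main} can always be chosen to be embedded.

\section{Background and Notation}\label{sec:back}

Throughout, $M$ is a connected Riemannian three-manifold, which we regard as isometrically embedded in a Euclidean space. A {\em domain} is a closed subset that is a three-dimensional submanifold with smooth boundary; it may be disconnected or noncompact. The mean curvature $H$ of its boundary is the divergence of the outer unit normal $\nu$, so small balls have $H>0$. {\em Strictly mean concave} means $H<0$.

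The normal graph of a function $u$ has mean curvature $H-\cJ u$, up to quadratic terms, where $\cJ=\Delta+|\II|^2+\Ric(\nu,\nu)$. A minimal surface is {\em stable} if $-\cJ\geq0$ on compactly supported functions on its two-sided cover.

For a smooth function $f$ we put $H_f=\operatorname{div}(\nabla f/|\nabla f|)$ where $df\neq0$. We call $f$ {\em strictly $2$-convex} at $x$ if its Hessian has positive trace on every plane of $T_xM$. When $df(x)\neq0$, this implies $H_f(x)>0$. Conversely, if $H_f(x)>0$, then $e^{af}$ is strictly $2$-convex at $x$ for large $a$.

\paragraph{Barriers.} Let $h$ be a smooth function and $U\subset M$ an open set. A relatively closed set $Z\subset U$ is an {\em $h$-barrier in $U$} if $H_f(x)\leq h(x)$ whenever $f$ is smooth, $df(x)\neq0$ and $f|_Z$ has a local maximum at $x$. We omit $U$ if $U=M$. A domain with $H\leq h$ is an $h$-barrier. We use two elementary facts:
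\begin{enumerate}[\em {1}.a\rm)]
\item The closure of a union of $h$-barriers is an $h$-barrier. So is a local Hausdorff limit of $h_k$-barriers, if $h_k\to h$ locally uniformly. (Subtract $\dist(\cdot,x)^4$ from $f$ to make the maximum strict, and use the nearby maxima on the approximating sets.) Hence every closed set contains a largest $h$-barrier.
\item If $Z$ is an $h$-barrier, $Z'\supset Z$ is closed, and $Z'\setminus Z$ is an $h$-barrier in $M\setminus Z$, then $Z'$ is an $h$-barrier.
\end{enumerate}

\paragraph{Minimizers.} For sets of locally finite perimeter we consider $\cA_h(F)=\Per(F)-\int_Fh$. Two sets that differ in a compact region are compared by computing on a neighborhood of that region. We identify sets that agree almost everywhere, and $\supp F$ is the support of the characteristic function. Recall that
\begin{equation}\label{submod}
\cA_h(E\cap F)+\cA_h(E\cup F)\leq\cA_h(E)+\cA_h(F).
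\end{equation}
We say that $F$ is {\em $h$-outward minimizing} in $U$ if $\cA_h$ cannot be decreased by adding to $F$ a relatively compact subset of $U$. By (\ref{submod}), this is equivalent to
\begin{equation}\label{outward}
\cA_h(F\cap E)\leq\cA_h(E),\qquad\forall E\Subset U.
\end{equation}
This property gives local bounds for the perimeter, passes to $L^1_{loc}$ limits, and persists if $h$ is lowered. {\em Inward minimizing} sets are defined by removing subsets instead.

If $F$ is $h$-inward minimizing in $U$, then $\supp F$ is an $h$-barrier in $U$. Indeed, suppose that $f$ has a strict local maximum on $\supp F$ at $x$, with $H_f(x)>h(x)$. Let $E$ be the part of $F$ near $x$ where $f>f(x)-s$. For almost every small $s>0$, the divergence theorem for $\nabla f/|\nabla f|$ gives $\Per(F)-\Per(F\setminus E)\geq\int_EH_f>\int_Eh$, a contradiction. In the same way, if $F$ is $h$-outward minimizing, then $\supp(M\setminus F)$ is a $(-h)$-barrier.

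Consequently, the boundary of a minimizer of $\cA_h$ does not touch a smooth inner obstacle with $H<h$, nor a smooth outer obstacle with $H>h$. Minimizers exist in compact regions, and away from the obstacles they are domains with $H=h$; see \cite{maggi,morgan}.

\paragraph{Small disks.} Take $x\in M$, an orthonormal frame $e=(e_1,e_2,e_3)$ at $x$, and a harmonic quadratic form $q$ on $\R^2$. In the coordinates $y\mapsto\exp_x(r\sum y_je_j)$, the metric divided by $r^2$ is Euclidean up to $O(r^2)$. On $\overline{D(0,3)}$, the Laplacian is an isomorphism onto $C^{0,1/2}$ from the space of $C^{2,1/2}$ functions that are affine on the boundary and vanish at $0$ together with their differential. So, for small $r$, the implicit function theorem gives a minimal graph $y_3=rq+v$, with $v=O(r^2)$ in that space.

We parametrize this graph conformally by $F:\overline{D(0,3)}\to M$, with $F(0)=x$ and the positive real direction at $0$ going to the direction of $e_1$. The {\em small disk} $F$ depends smoothly on $(x,e,q,r)$.

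Suppose that $d\rho(x)\neq0$ and $H_\rho(x)>0$. We call $(e,q)$ {\em adapted} to $\rho$ if $e_3=\nabla\rho/|\nabla\rho|$ and $-2|\nabla\rho|q$ is the trace-free part of the Hessian of $\rho$ on $\ker d\rho$. On the graph we then have $\rho=\rho(x)+\frac14r^2|\nabla\rho|H_\rho|y|^2+O(r^3|y|^2)$. Therefore
\begin{equation}\label{gain}
\rho(F(w))\geq\rho(x)+cr^2|w|^2,\qquad 0<r\leq r_0,
\end{equation}
where $c,r_0>0$ are uniform for compact families of such data.

\section{Proof of the Theorems}

The theorems follow from three lemmas. The first one deals with the case where (H1) fails. For complete manifolds it is essentially known \cite{gromov,monte,song}.

\begin{lemma}\label{concave}
If $M$ is noncompact and contains a nonempty compact domain with strictly mean concave boundary, then $M$ contains a properly embedded minimal surface of finite area.
\end{lemma}

\begin{lemma}\label{exhaustion}
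Under the hypotheses of Theorem \ref{disks}, there are domains $\emptyset=A_0\subset A_1\subset A_2\subset\cdots$ such that:
\begin{enumerate}[(a)]
\item every compact subset of $M$ lies in some $A_i$;
\item given a compact set $L$, every neighborhood of $A_i$ contains a domain $A'\supset A_i$ with $H>0$ on $\partial A'\cap L$;
\item no nonempty $0$-barrier in $M\setminus A_i$ is contained in $A_{i+1}$.
\end{enumerate}
\end{lemma}

By a {\em disk} we mean a smooth minimal immersion $X:\overline\dd\to M$, not necessarily conformal. Let $U,U'\subset W$ be open subsets of $M$. We write $U\push U'$ in $W$ if the following holds. Given $\epsilon>0$, $r\in(0,1)$ and a disk $X$ with $X(\partial\dd)\subset U$ and $X(\{r\leq|\zeta|\leq1\})\subset W$, there is a disk $Y$ such that:
\begin{enumerate}[\bf ({Y}1)]
\item $\|Y-X\|_{C^2(\{|\zeta|\leq r\})}<\epsilon$;
\item $Y(\{r\leq|\zeta|\leq1\})\subset W$;
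\item $Y(\partial\dd)\subset U'$;
\item the identity of $\dd$ is $(1+\epsilon)$-quasiconformal between the metrics induced by $X$ and $Y$.
\end{enumerate}
This relation is transitive, and it holds when $U\subset U'$.

\begin{lemma}\label{pushing}
Let $\{A_i\}$ be as in Lemma \ref{exhaustion} and put $W_i=M\setminus A_i$. Then $W_i\push W_{i+1}$ in $W_i$, for every $i\geq0$.
\end{lemma}

In informal terms, a barrier is what could stop the boundary of a disk on its way out. Property {\em (c)} says that there is none between consecutive domains, and Lemma \ref{pushing} says that nothing else is in the way. Lemma \ref{exhaustion} is proved in Section \ref{sec:exh}, Lemma \ref{pushing} in Sections \ref{sec:push} and \ref{sec:RH}, and Lemma \ref{concave} in Section \ref{sec:concave}.

\paragraph{Theorem \ref{disks}.} Let $X_0$ be a conformal disk, and fix $r_0\in(0,1)$ and a small $\epsilon_0>0$. Note that $W_0=M$. We construct disks $X_i$ and numbers $r_i\nearrow1$, $\epsilon_i>0$ with these properties for $i\geq1$:
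\begin{enumerate}[\bf ({T}1)$_{i}$]
\item $\|X_i-X_{i-1}\|_{C^2(\{|\zeta|\leq r_{i-1}\})}<\epsilon_{i-1}$;
\item $X_i(\{r_{i-1}\leq|\zeta|\leq1\})\subset W_{i-1}$ and $X_i(\{r_i\leq|\zeta|\leq1\})\subset W_i$;
\item the identity is $(1+\epsilon_{i-1})$-quasiconformal between the metrics induced by $X_{i-1}$ and $X_i$;
\item $\epsilon_i<\epsilon_{i-1}/2$, and every map from $\{|\zeta|\leq r_i\}$ to the Euclidean closure of $M$ that is within $2\epsilon_i$ of $X_i$ in $C^2$ is an immersion into $M$ and sends $\{r_{i-1}\leq|\zeta|\leq r_i\}$ into $W_{i-1}$.
\end{enumerate}
At each step we obtain $X_i$ from Lemma \ref{pushing}, then take $r_i$ close to $1$, and finally take $\epsilon_i$ small. The sequence converges in $C^2_{loc}(\dd)$ to a map $\chi:\dd\to M$.
\begin{itemize}
\item $\chi$ is an immersion with zero mean curvature, by (T1) and (T4). By elliptic regularity it is smooth in isothermal coordinates.
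\item $\chi$ is proper. Indeed, $\chi(\{r_i\leq|\zeta|<1\})\subset W_i$ for all $i$, and each compact set misses some $W_i$.
\item $\chi$ has the conformal type of a disk. By (T3), there is a $K$-quasiconformal homeomorphism $\psi$ of $\dd$, with $K=\prod(1+\epsilon_i)$, such that $\chi\circ\psi$ is conformal.
\end{itemize}
If $\psi$ is normalized to fix $0$ and $1$, it tends to the identity as $\epsilon_0\to0$. Since $\chi$ is within $2\epsilon_0$ of $X_0$ on $\{|\zeta|\leq r_0\}$, Theorem \ref{disks} follows.

\paragraph{Theorem \ref{main}.} We may assume that $M$ is connected. For compact $M$ we use \cite{pitts} (see also \cite{guaraco}). Let $M$ be noncompact. If (H1) fails we apply Lemma \ref{concave}, and if (H2) fails there is nothing to prove. Otherwise we apply Theorem \ref{disks} to a small disk.

\paragraph{Corollary \ref{ricci}.} From a compact domain there starts a ray that minimizes the distance to the domain. If $H<0$ and $\Ric\geq0$, the Riccati equation produces a focal point on this ray, which is impossible. So (H1) holds. Hypothesis (H2) holds because a three-manifold with $\Ric>0$ contains no complete two-sided stable minimal surface \cite{sy}.

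\section{Proof of Lemma \ref{exhaustion}}\label{sec:exh}

We first describe limits of outward minimizing domains. This allows us to choose a maximal sequence of them. Then we show that a barrier violating {\em (c)} would give a larger sequence.

\subsection{Limits of outward minimizing domains}

\begin{lemma}\label{compact}
Let $f_k\to h\geq0$ smoothly on compact subsets of an open set $U$. Let $F_k$ be $f_k$-outward minimizing domains with $H=f_k$, in open sets that exhaust $U$. Then a subsequence converges, in $L^1_{loc}$ and in the local Hausdorff sense, to a disjoint union $A\cup S$. Here $A$ is an $h$-outward minimizing domain in $U$ with $H=h$, and $S$ is a properly embedded stable minimal surface in $U$; either may be empty. Moreover, $\partial F_k\to\partial A\cup S$.
\end{lemma}

{\em Proof.} The first variation of $\cA_{f_k}$ vanishes at $F_k$, so outward minimality gives
\begin{equation}\label{stab}
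\int_{\partial F_k}\left(|\II|^2+\Ric(\nu,\nu)+\partial_\nu f_k\right)u^2\leq\int_{\partial F_k}|\nabla u|^2
\end{equation}
for compactly supported $u\geq0$, and hence for all compactly supported $u$. The curvature of $\partial F_k$ is then locally bounded. Otherwise, rescaling would give a complete nonflat two-sided stable minimal surface in $\R^3$, contrary to \cite{fcs}. The area is locally bounded by (\ref{outward}).

So, along a subsequence, near any point $x$ the surface $\partial F_k$ consists of a fixed number of disjoint graphs, converging smoothly to mutually tangent graphs through $x$. The layers between them belong alternately to $F_k$ and to its complement. No complementary layer lies between two of the graphs: filling it in over a disk of small radius $r$ would remove area about $2\pi r^2$ at a cost of $O(r^3)+o(1)$. Thus there are at most two graphs.

If there is one, the limit is a domain with $H=h$ near $x$. If there are two, $F_k$ is the layer between them. Since $h\geq0$, the strong maximum principle shows that the two limit graphs coincide, are minimal, and lie in $\{h=0\}$. These points form $S$. Its two-sided cover is a smooth limit of pieces of $\partial F_k$, and $dh=0$ on $\{h=0\}$, so $S$ is stable by (\ref{stab}). Finally, (\ref{outward}) passes to the limit. \hfill$\Box$

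\medskip
When $U=M$, (H2) gives $S=\emptyset$. By (\ref{stab}), it also gives the following, for $h\geq0$:
\begin{equation}\label{meets}
\begin{split}
&\text{\em if $A$ is an $h$-outward minimizing domain with $H=h$,}\\
&\text{\em then every component of $\partial A$ meets $\{h>0\}$.}
\end{split}
\end{equation}

\subsection{A maximal sequence}

Exhaust $M$ by nonempty compact domains $K_i\subset\intc K_{i+1}$, $i\geq1$. Choose smooth functions $b_i\geq0$, supported in $\intc K_{i+1}$, with $b_i>0$ on $K_i$ and $b_i>H$ on $\partial K_i$. Put $h_0=0$ and $h_i=b_1+\cdots+b_i$.

We call a sequence of domains $\{A_i\}_{i\geq1}$ {\em admissible} if, for all $i$:
\begin{enumerate}[\em {2}.a\rm)]
\item $K_i\subset A_i\subset A_{i+1}$ and $A_i\neq M$;
\item $A_i$ is $h_i$-outward minimizing, and $H=h_i$ on $\partial A_i$.
\end{enumerate}

Admissible sequences exist. Take smooth functions $g_k<0$ with $g_k=-1/k$ on $K_{k-1}$ and $g_k<H$ on $\partial K_k$. By (\ref{submod}) there is a largest minimizer $F_{i,k}$ of $\cA_{h_i+g_k}$ among the sets between $K_i$ and $K_k$. Since $h_i\leq h_{i+1}$, (\ref{submod}) also shows that $F_{i,k}\cup F_{i+1,k}$ solves the problem with index $i+1$. Hence $F_{i,k}\subset F_{i+1,k}$.

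For fixed $i$ and large $k$, the boundary of $F_{i,k}$ touches neither obstacle, so $F_{i,k}$ is a compact domain with $H=h_i+g_k$. By (H1), its boundary meets the compact set $\supp h_i$. Lemma \ref{compact} and a diagonal argument give, as $k\to\infty$, limits $A_i$ with nonempty boundary. They form an admissible sequence.

Order the admissible sequences by termwise inclusion. If $\mu$ is a finite measure with smooth positive density, then $\sum2^{-i}\mu(A_i)$ is strictly increasing for this order. So every chain has a cofinal nondecreasing sequence. Its termwise limit is admissible by Lemma \ref{compact}; the condition $A_i\neq M$ survives because, by (\ref{meets}), all the boundaries with index $i$ meet $\supp h_i$. By Zorn's lemma there is a maximal admissible sequence. We fix one and put $A_0=\emptyset$. Property {\em (a)} is clear.

\paragraph{Property {\em (b)}:} By (\ref{meets}), the compact set $C=\partial A_i\cap L\cap\{h_i=0\}$ lies in the interior of a smooth compact region of $\partial A_i$ containing no whole component of $\partial A_i$. By (\ref{stab}) and the strict monotonicity of eigenvalues, the first Dirichlet eigenvalue of $-\cJ-\partial_\nu h_i$ is positive on each component of this region. Cutting off the eigenfunctions, we get a compactly supported $u\geq0$ with $\cJ u<0$ near $C$. The outer graph of $\epsilon u$ has mean curvature $h_i-\epsilon\cJ u+O(\epsilon^2)$. For small $\epsilon>0$ this is positive over a fixed neighborhood of $\partial A_i\cap L$, and the graph bounds the required domain $A'$.

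\subsection{The largest barrier}

Fix $i\geq0$, write $h=h_i$, and let $Z$ be the largest $h$-barrier contained in $A_{i+1}$. Then $A_i\subset Z$. By {\em 1.b}), Property {\em (c)} will follow once we prove that $Z=A_i$.

\paragraph{$Z$ does not meet $\partial A_{i+1}$.} At a common point $x$ we have $h_{i+1}(x)\leq h(x)$, so $b_{i+1}(x)=0$. Thus $h_{i+1}(x)=0$, and $h=0$ near $x$. In view of (\ref{meets}), it suffices to show that $Z\cap\partial A_{i+1}$ is open in $\partial A_{i+1}$. We use Hopf's argument.

If the set is not open, there is a closed coordinate disk $\{|y|\leq R\}$ in $\partial A_{i+1}$ meeting $Z$ in just one point $x$, which lies on its boundary. For large $a$, the function $u=e^{-a|y|^2}-e^{-aR^2}$ has $u(x)=0$ and $\cJ u(x)>0$. Let $\sigma$ be the signed distance to $\partial A_{i+1}$, positive inside, and put $f=\epsilon u-\sigma$.

Fix a small neighborhood of $x$. For small $\epsilon$, $f$ is negative where $Z$ meets the boundary of this neighborhood. So $f|_Z$ has an interior maximum, with value $s\in[0,\epsilon\max u]$. The level set $\{f=s\}$ has mean curvature $h_{i+1}+\cJ(\epsilon u-s)+O(\epsilon^2)$, which is positive if the neighborhood is small enough. This contradicts the barrier property.

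\paragraph{$Z$ is smooth.} Let $x\in\partial Z$, and let $B\subset A_{i+1}$ be a small closed ball centered at $x$, with $H>0$ on $\partial B$. Put $d=\dist(\cdot,Z)$. For small $\delta>0$ choose domains $O$ and $O'$ with
$$Z\subset\intc O\subset O\subset\{d<\delta^2\},\qquad\{d\leq\delta\}\subset O'\subset\{d<2\delta\}.$$
Choose a smooth $\psi\geq h+\delta$ such that $\psi=h+\delta$ on $\{d\geq\delta^2\}$ and $\psi>H$ on $\partial O\cap B$. Let $F_\delta$ minimize $\cA_\psi$ among the sets that contain $O$ and agree with $O'$ outside $B$. Put $G=\supp(M\setminus F_\delta)$.

We claim that $d\geq\delta^2$ on $G$. Otherwise $d|_G$ attains its minimum $t<\delta^2$ at some $y\in B$. Near $y$, the set $F_\delta$ is $\psi$-outward minimizing, so $G$ is a $(-\psi)$-barrier there, contained in $B\setminus\intc O$. Hence $y\notin\partial B\cup\partial O$. Therefore $t>0$, and $\partial F_\delta$ is smooth near $y$ with $H\geq h+\delta$.

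Let $z\in Z$ be at distance $t$ from $y$. Bend $\partial F_\delta$ slightly and strictly into $G$, keeping the tangency at $y$ and losing at most $\delta/2$ of mean curvature. The new surface has no focal point on the segment from $y$ to $z$. Its normal exponential map thus defines a smooth distance function $s$ near $z$, with $s\geq t=s(z)$ on $Z$. Along the segment, the mean curvature of the parallel surfaces has derivative $|\II|^2+\Ric(\nu,\nu)\geq-C$. Testing $Z$ with $-s$, we find
$$h(y)+\delta/2-Ct\leq h(z)\leq h(y)+Ct,$$
with $C$ independent of $\delta$. This is absurd for small $\delta$, and the claim follows.

So, in $\intc B$, the set $F_\delta$ is an $(h+\delta)$-outward minimizing domain with $H=h+\delta$. It is also $(h+\delta)$-inward minimizing in $M\setminus O'$. By {\em 1.a}) and {\em 1.b}), any local Hausdorff limit of $\supp F_\delta$ as $\delta\to0$ is an $h$-barrier between $Z$ and $Z\cup B$. It must equal $Z$. Now Lemma \ref{compact}, applied in $\intc B$, describes $Z$ near $x$. We conclude that $Z$ is the disjoint union of a domain with $H=h$ and a properly embedded minimal surface $S$.

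Suppose that $S$ is unstable. On a smooth compact region of its two-sided cover, take a positive first Dirichlet eigenfunction with negative eigenvalue. Add a small multiple of a nonnegative function that equals the squared distance to the boundary near the boundary. We get $u\geq0$, vanishing on the boundary, with $\cJ u>0$ on the closed region. The graph of $\epsilon u$ has $H<0$. Adding to $Z$ the layer under this graph gives, by {\em 1.b}), a larger $h$-barrier in $A_{i+1}$, which is impossible. Hence $S$ is stable, and it is empty by (H2).

\paragraph{$Z$ is $h$-outward minimizing.} Given a compact domain $K$, let $F$ minimize $\cA_h$ among the sets between $Z$ and $Z\cup K$. Since $A_{i+1}$ is $h$-outward minimizing, (\ref{submod}) shows that $F\cap A_{i+1}$ is also a minimizer. It is inward minimizing in $M\setminus Z$, so its support is an $h$-barrier and equals $Z$. Thus $Z$ is itself a minimizer.

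\medskip
If $i\geq1$, replacing $A_i$ by $Z$ therefore gives an admissible sequence, and $Z=A_i$ by maximality. If $i=0$, then $\partial Z=\emptyset$ by (\ref{meets}), and $Z=\emptyset$ because $Z\neq M$. This proves Lemma \ref{exhaustion}.

\section{Proof of Lemma \ref{pushing}}\label{sec:push}

We write $W=W_i$, and all the relations $\push$ are taken in $W$. The basic deformation is the following one. It is proved in Section \ref{sec:RH}.

\begin{lemma}\label{RH}
Let $X$ be a disk with $X(\{r\leq|\zeta|\leq1\})\subset W$, and let $U'\subset W$ be open. Let $F:\partial\dd\times\overline{D(0,2)}\to M$ be a smooth map such that, for each $p\in\partial\dd$:
\begin{enumerate}[(a)]
\item $F(p,\cdot)$ is a conformal minimal immersion with $F(p,0)=X(p)$;
\item its tangent plane at $0$ differs from that of $X$ at $p$;
\item $F(p,\overline\dd)\subset W$ and $F(p,\partial\dd)\subset U'$.
\end{enumerate}
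Then, for every $\epsilon>0$, there is a disk $Y$ satisfying {\rm (Y1)--(Y4)}.
\end{lemma}

Let $\Gamma\subset W$ be the boundary curve of the disk that we have to push. We first sweep out the relevant part of $A_{i+1}$ by the zero sets of a path of functions. Then we make the curve follow this path.

\subsection{A path of defining functions}

A {\em cut} of a closed set $Z$ replaces it by $Z\cap\{f\leq0\}$, where $f$ is smooth, equals $-2$ outside a compact subset of $W$, and is strictly $2$-convex on $Z\cap\{f\geq0\}$. The family of sets obtained from $A_{i+1}$ by finitely many cuts is closed under finite intersections. Let $Z_\infty$ be the intersection of all of them.

The set $Z_\infty\cap W$ is a $0$-barrier in $W$. If not, some $f$ has a strict local maximum on $Z_\infty$ at a point $x\in W$ where $f$ is strictly $2$-convex. After adding a constant and cutting off, we have $f(x)>0$, $f=-2$ outside a compact subset of $W$, and $f$ is strictly $2$-convex on $Z_\infty\cap\{f\geq0\}$. By compactness, $f$ defines a cut of some member of the family. This cut removes $x$, a contradiction.

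By Lemma \ref{exhaustion}{\em (c)}, $Z_\infty\cap W=\emptyset$. So there are finitely many successive cuts $f_1,\ldots,f_m$ of $A_{i+1}$ whose result misses $\Gamma$. Let $L\subset W$ be a compact set whose interior contains the supports of all the $f_k+2$. Take $A'\supset A_{i+1}$ as in Lemma \ref{exhaustion}{\em (b)}, so close to $A_{i+1}$ that $f_1,\ldots,f_m$ are also successive cuts of $A'$ whose result misses $\Gamma$. Write $A'=\{u_0\leq0\}$, where $|u_0|\leq1$, $0$ is a regular value of $u_0$, and $u_0$ is strictly $2$-convex on $\partial A'\cap L$.

Let $\cR$ be the set of smooth functions $\rho$ that agree with $u_0$ outside a compact subset of $\intc L$ and are strictly $2$-convex at their zeros in $L$. They satisfy $\{\rho>0\}\subset W$. A {\em path} in $\cR$ is understood to be continuous in $C^\infty$, with all its functions equal to $u_0$ outside one compact set $L'\subset\intc L$.

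We use a regularized maximum $\max_\eta(a,b)$. This is a smooth convex function whose partial derivatives are nonnegative with sum $1$. It lies between $\max(a,b)$ and $\max(a,b)+\eta$, and it equals $\max(a,b)$ when $|a-b|\geq\eta$. Define inductively
$$u_{k,s}=\max\nolimits_{\eta_k}(u_{k-1},f_k-s)\quad(s\geq0),\qquad u_k=u_{k,0}.$$
At a zero of $u_{k,s}$ both arguments are nonpositive, and any argument with nonzero partial derivative is at least $-2\eta_k$. Also, $\{u_{k-1}\leq0\}$ lies in the result of the first $k-1$ cuts of $A'$. So, if $\eta_k$ is small, those arguments are strictly $2$-convex at every such zero in $L$. It follows that $u_{k,s}\in\cR$ for all $s\geq0$.

For large $s$ we have $u_{k,s}=u_{k-1}$. Thus $u_m$ is joined to $u_0$ by a path in $\cR$. Since $\Gamma\subset\{u_m>0\}$ and $\{u_0>0\}\subset W_{i+1}$, it remains to prove:
\begin{equation}\label{claim}
\text{\em if $\rho_t$, $0\leq t\leq1$, is a path in $\cR$, then $\{\rho_0>0\}\push\{\rho_1>0\}$.}
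\end{equation}

\subsection{Regular paths}\label{sec:reg}

Suppose first that $0$ is a regular value of every $\rho_t$. Choose $a>0$ such that $d\rho_t\neq0$ and $H_{\rho_t}>0$ on $L\cap\{|\rho_t|\leq3a\}$, for all $t$. Let $L''\subset\intc L$ be a compact neighborhood of $L'$. Fix $r_0$ so small that (\ref{gain}) holds for all the adapted small disks centered in these sets, and that those centered outside $L''$ miss $L'$. Put $b=\min(a,cr_0^2)$.

Let $X$ be a disk with $\rho_t\circ X>0$ on $\partial\dd$, and set
$$J=\{p\in\partial\dd\::\:X(p)\in L'',\ \rho_t(X(p))\leq2a\}.$$
Since $X^*TM$ is trivial, we can choose smooth data $(e(p),q(p))$ along $\partial\dd$ that are adapted to $\rho_t$ on a neighborhood $J'$ of $J$. Choose a smooth radius in $(0,r_0]$ that equals $r_0$ on $J$ and is very small outside $J'$. Let $F(p,\cdot)$ be the resulting small disks.

All these disks lie in $\{\rho_t>0\}$, by (\ref{gain}) on $J'$ and by smallness elsewhere. Moreover $\rho_t>b$ on $F(p,\partial\dd)\cap L'$. For $p\in J$ this follows from (\ref{gain}). For $p\notin J$, either the disk misses $L'$ or $\rho_t>a$ on it. Hence all the circles $F(p,\partial\dd)$ lie in $\{\rho_{t'}>0\}$, provided that $\sup|\rho_t-\rho_{t'}|<b$.

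A small generic change of the frames preserves these inclusions and gives hypothesis {\em (b)} of Lemma \ref{RH}. Thus $\{\rho_t>0\}\push\{\rho_{t'}>0\}$. As $b$ depends neither on $t$ nor on $X$, finitely many steps prove (\ref{claim}) for regular paths.

\subsection{Crossing a critical point}\label{sec:crit}

Let $\rho\in\cR$ have exactly one critical zero $p$, and assume that it is nondegenerate. Let $\beta\geq0$ be smooth, supported in $\intc L$, and equal to $1$ near $p$. We show that, for small $\epsilon>0$,
\begin{equation}\label{cross}
\{\rho+\epsilon\beta>0\}\push\{\rho-\epsilon\beta>0\}.
\end{equation}
By $2$-convexity, $\rho=x^2+y^2\pm z^2$ in a coordinate cube around $p$, on which we may assume $\beta=1$. We modify $\rho+\epsilon\beta$ inside the cube to get a function $g$.
\begin{itemize}
\item If the sign is $+$, we subtract $\epsilon$ times a cutoff function that equals $1$ near $p$.
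\item If the sign is $-$, let $\vartheta:\R\to[0,1]$ be even, with $\vartheta(s)=0$ for $|s|\leq1$ and $\vartheta(s)=1$ for $|s|\geq R$. Put $\mu(z)=\vartheta(z/\sqrt\epsilon)(z^2-\epsilon)\geq0$. Given $\gamma>0$, we have $\mu''\leq2+\gamma$ if $R$ is large and $\vartheta$ varies slowly as a function of $\log|s|$. We take $g=x^2+y^2-\mu(z)$ in a fixed cylinder around the $z$-axis, and join it to $\rho+\epsilon$ with a cutoff in $(x,y)$. The two functions differ only where $|z|\leq R\sqrt\epsilon$, and there both are bounded below by a positive constant outside the cylinder.
\end{itemize}
In both cases $\{g\leq0\}\subset\{\rho+\epsilon\beta\leq0\}\cup E$, where $E$ is the point $p$ or a segment of the $z$-axis.

Consider the path $g-\alpha\beta$, $0\leq\alpha\leq3\epsilon$, followed by the linear path from $g-3\epsilon\beta$ to $\rho-2\epsilon\beta$. It lies in $\cR$, and it is regular except at $\alpha=0$. This is clear outside the modified region, where the functions are $\rho+s\beta$ with $|s|\leq2\epsilon$. It is also clear for the sign $+$. For the sign $-$, the remaining zeros lie within $O(\sqrt\epsilon)$ of $p$, where the functions have the form $x^2+y^2-\widetilde\mu(z)$ with $\widetilde\mu''\leq2+\gamma$. These are strictly $2$-convex if $\gamma$ and $\epsilon$ are small. Their zeros are regular when $\widetilde\mu>0$, which holds except at $\alpha=0$.

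Now let $X(\partial\dd)\subset\{\rho+\epsilon\beta>0\}$. By general position there is a diffeomorphism $\psi$, supported in the cube and arbitrarily close to the identity, such that $\psi(X(\partial\dd))$ misses $E$ and stays in $\{\rho+\epsilon\beta>0\}$. Then $(g-\alpha\beta)\circ\psi>0$ on $X(\partial\dd)$ for some $\alpha>0$. The rest of the path, composed with $\psi$, is a regular path in $\cR$. By Section \ref{sec:reg}, we can push the boundary into $\{(\rho-2\epsilon\beta)\circ\psi>0\}\subset\{\rho-\epsilon\beta>0\}$. This proves (\ref{cross}).

\subsection{General paths}

Fix $t_0$, and a function $\beta\geq0$ supported in $\intc L$ that equals $1$ near a compact neighborhood $L''$ of $L'$. Take $\sigma>0$ small. Choose a $C^2$-small function $v$, with $|v|<\sigma/2$, such that the critical points of $\rho=\rho_{t_0}+\beta v$ in $L''$ are nondegenerate and have distinct values different from $\pm\sigma$.

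The functions $\rho-s\beta$, $|s|\leq\sigma$, belong to $\cR$, and their critical zeros lie in $L''$. Sections \ref{sec:reg} and \ref{sec:crit} give $\{\rho+\sigma\beta>0\}\push\{\rho-\sigma\beta>0\}$. For $t$ near $t_0$ we have $\rho-\sigma\beta\leq\rho_t\leq\rho+\sigma\beta$. Hence $\{\rho_t>0\}\push\{\rho_{t'}>0\}$ for all $t,t'$ near $t_0$. The compactness of $[0,1]$ gives (\ref{claim}), and with it Lemma \ref{pushing}.

\section{Proof of Lemma \ref{RH}}\label{sec:RH}

After a diffeomorphism of $\overline\dd$, we may assume that $X$ is conformal. We will construct disks $Y_n$ such that, as $n\to\infty$:
\begin{enumerate}[\em {3}.a\rm)]
\item $Y_n\to X$ in $C^2_{loc}(\dd)$, and the dilatation of $Y_n$ tends uniformly to $1$;
\item each point $Y_n(\zeta)$ is within $o(1)$ of $X(\zeta)$ or of $F(\partial\dd\times\overline\dd)$;
\item $Y_n(\partial\dd)$ is within $o(1)$ of $F(\partial\dd\times\partial\dd)$.
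\end{enumerate}
These properties imply the lemma. We use the notation
$$\zeta=e^{t+i\theta},\quad\delta=n^{-1/2},\quad\ell=nt,\quad\omega=\sqrt2\,\zeta^n,\quad\tau=(\delta^2+|\omega|^2)^{1/2},$$
and we write $X(t,\theta)$ and $F(\theta,w)$. The new surface will resemble $X$ where $|\omega|\ll\delta$, and $F(\theta,\omega^2)$ where $|\omega|\gg\delta$.

\subsection{The formal expansion}

A dot denotes the complex bilinear extension of the Euclidean product. Put
$$\phi_0=\tfrac12(X_t-iX_\theta)(0,\theta),\qquad\phi_2=2F_w(\theta,0).$$
These are null vectors in the complexified tangent space of $M$ at $X(0,\theta)$. By {\em (b)} they are not proportional, so $\phi_0\cdot\phi_2\neq0$. Replacing $F(\theta,w)$ by $F(\theta,e^{i\theta}w)$ if necessary, we may assume that this function of $\theta$ has even winding number. Then
$$\phi_1=\sqrt{2/(\phi_0\cdot\phi_2)}\;\phi_0\times\phi_2$$
is well defined. The three vectors form a basis, and $\phi=\delta^2\phi_0+\delta\omega\phi_1+\omega^2\phi_2$ satisfies $\phi\cdot\phi=0$.

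For the moment we regard $\theta,\ell,\omega,\delta$ as independent variables. Differentiation with respect to $\xi=n(t+i\theta)$ becomes the operator
$$\partial=\partial_0-\tfrac i2\delta^2\partial_\theta,\qquad\partial_0=\omega\partial_\omega+\tfrac12\partial_\ell.$$
Let $\Pi$ be the nearest point projection onto $M$. We look for a map
\begin{equation}\label{ansatz}
Z=\Pi\left(X(\delta^2\ell,\theta)+\left[F(\theta,\omega^2)-X(0,\theta)+2\re(\delta\omega\phi_1)+P\right]\right).
\end{equation}
Here $P$ is a real polynomial in $\delta,\omega,\overline\omega,\ell$ that vanishes for $\delta=0$ and for $\omega=0$. Its coefficients are smooth functions of $\theta$ with values in the complexified tangent space at $X(0,\theta)$.

Let $T$ be the component of $\partial\overline\partial Z$ tangent to $M$, and let $Q=\partial Z\cdot\partial Z$. They measure the failure of $Z$ to be harmonic and conformal, and
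\begin{equation}\label{bianchi}
\overline\partial Q=2\,\partial Z\cdot T.
\end{equation}
Both vanish for $\omega=0$, where $Z=X$, and for $\delta=0$, where $Z=F(\theta,\omega^2)$.

The Taylor coefficients of these maps in $(\delta,\omega,\overline\omega)$ are polynomials in $\ell$. We write $\mathcal O_k$ for terms of degree at least $k$ in $(\delta,\omega,\overline\omega)$. We claim that, for each $k\geq3$, there is a choice of $P=\mathcal O_3$ with
\begin{equation}\label{formal}
T=\mathcal O_k,\qquad Q=\mathcal O_{k+2}.
\end{equation}
For $k=3$ we take $P=0$. Indeed, $\partial Z=\phi+\mathcal O_3$, $\overline\partial_0\phi=0$ and $\phi\cdot\phi=0$.

Assume (\ref{formal}). Adding to $P$ a term $V$ of degree $k$ changes $T$ by $\partial_0\overline\partial_0V+\mathcal O_{k+1}$ and $Q$ by $2\phi\cdot\partial_0V+\mathcal O_{k+3}$. On $\omega^a\overline\omega^bp(\ell)$, the operator $\partial_0\overline\partial_0$ acts as $(a+\frac12\partial_\ell)(b+\frac12\partial_\ell)$, which is surjective on polynomials. The part of $T$ of degree $k$ is tangent to $M$ at $X(0,\theta)$, and it vanishes for $\delta=0$ and for $\omega=0$. So an allowed term $V$ removes it.

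After this correction, (\ref{bianchi}) shows that the part of $Q$ of degree $k+2$ is annihilated by $\overline\partial_0$. It therefore has the form $\sum_{j=1}^{k+1}q_j(\theta)\omega^j\delta^{k+2-j}$. Since $\phi_0,\phi_1,\phi_2$ form a basis, it can be cancelled by a further term
$$V=2\re\sum_{j=1}^{k-1}v_j(\theta)\,\omega^j\delta^{k-j}.$$
This term satisfies $\partial_0\overline\partial_0V=0$. We have obtained (\ref{formal}) for $k+1$.

\subsection{The approximate solution}

Fix $k\geq6$, to be specified later, and a small $t_0>0$ independent of $k$. We give the variables their actual values, and multiply the square bracket in (\ref{ansatz}) by a cutoff in $t$ that equals $1$ for $t\geq-t_0$ and $0$ for $t\leq-2t_0$. For large $n$ this defines $Z:\overline\dd\to M$.

We use the coordinate $\eta=n\zeta$, and put $\Omega_s=\{\eta:|\omega|^2<s\}$, so that $\Omega_2=D(0,n)$. For $t\geq-2t_0$ the change between $\xi$ and $\eta$ is conformal, with bounded derivatives in both directions. Note that $|\nabla\log\tau|$ is bounded. For large $n$ we have:
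\begin{enumerate}[\bf ({P}1)]
\item $C_0^{-1}\tau^2\leq|\nabla Z|\leq C_0\tau^2$, and $|\nabla^jZ|\leq C\tau^2$ for $j\geq2$;
\item $|\nabla^jT|+|\nabla^jQ|\leq C\delta\tau^{k-2}$ for $j\geq0$, so $Z$ is an almost conformal immersion;
\item $|\nabla^2Z\cdot\nu|\leq C_0(\tau^4+\delta|\omega|)$, where $\nu$ is the unit normal of $Z$ in $M$.
\end{enumerate}
No constant depends on $n$, and {\em $C_0$ does not depend on $k$}. For $t\leq-t_0$ these properties are clear, because $Z-X$ is exponentially small and $\tau$ is comparable to $\delta$. So let $t\geq-t_0$.

For fixed $\theta$ and $\ell$, the derivatives of $T$ and $Q$ in $(\delta,\omega,\overline\omega)$ are bounded by powers of $1+|\ell|$. Both maps vanish for $\delta=0$ and for $\omega=0$. By (\ref{formal}) and Taylor's formula, they are bounded by $C\delta|\omega|\tau^{k-2}(1+|\ell|)^N$ for some $N$. The same argument applies to their derivatives in $\xi$. Since $|\omega|=\sqrt2e^\ell$, we get (P2).

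Next, $P$ changes $Z$ and its derivatives by at most $C\delta|\omega|\tau(1+|\ell|)^N$. This is $o(\tau^4+\delta|\omega|)$, uniformly as $n\to\infty$. To see it, compare with $\delta|\omega|$ when $\delta^3\leq|\omega|\leq\delta^{1/3}$, and with $\tau^4$ otherwise. So it is enough to do the computations for (P1) and (P3) with $P=0$. In that case
\begin{equation}\label{leading}
Z=X+\re(2\delta\omega\phi_1+\omega^2\phi_2)+O\left(|\omega|\tau(|t|+\tau^2)\right),
\end{equation}
with the same bound for the derivatives of the error.

This gives the upper bounds in (P1), and also $\partial Z=\phi+O(\tau^2(|t|+\tau^2))$. As $|\phi|$ is comparable to $\tau^2$, the lower bound follows where $\tau$ is less than a small constant. Elsewhere it holds because $Z$ is close to $F(\theta,\omega^2)$.

Finally, $|t|\tau\leq\delta|t|+\delta^2|\ell\omega|=O(\delta)$, so (\ref{leading}) yields
$$\partial^2Z-\frac{2|\omega|^2}{\tau^2}\,\partial Z=O(\tau^4+\delta|\omega|).$$
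Together with the bound for $T$, this proves (P3).

\subsection{The linear equation}

Put $\lambda^2=\frac12|\nabla Z|^2$ and $\mathcal L=\Delta+\lambda^2(|\II|^2+\Ric(\nu,\nu))$, where $\Delta$ is the flat Laplacian in $\eta$. By (P1) and (P3), the potential of $\mathcal L$ is bounded in $C^1$, and its absolute value is at most $C_1m$, where
$$m=\delta^4+|\omega|^2+\frac{\delta^2|\omega|^2}{\tau^4}$$
and $C_1$ does not depend on $k$. We fix an integer $\kappa\geq12$ with $4(\kappa-2)\geq C_1+1$, and then we set $k=\kappa+14$.

Let $|f|_j(p)$ be the $C^{j,1/2}$ norm of $f$ on $D(p,\frac1{100})\cap\Omega_2$, and let $\|f\|=\sup\tau^{-\kappa-10}|f|_0$. We construct a linear operator $G$ such that
\begin{equation}\label{inverse}
\mathcal LGf=f,\qquad|Gf|_2\leq C\|f\|\,\tau^\kappa\quad\text{on }\Omega_{7/4}.
\end{equation}

For a smooth real weight $\varphi$ and a complex function $u$ with compact support, integration by parts gives the classical inequality
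\begin{equation}\label{carleman}
\int\Delta\varphi\,|u|^2e^\varphi\leq4\int|u_{\overline\eta}|^2e^\varphi,
\end{equation}
and the same with $u_\eta$ in place of $u_{\overline\eta}$.

Let $\Phi=\log\tau^2+|\omega|^2+|\zeta|^2$. Since $|\omega_\eta|\geq|\omega|$, we have $\Delta\Phi\geq4m$. The function $m\tau^4$ is a polynomial in $|\omega|^2$ with positive coefficients, so its logarithm is subharmonic. Hence $\Delta\log m\geq-2\Delta\Phi$.

Let $\varphi$ be the sum of $\kappa\Phi$ and a harmonic function, and let $u\in C_c^\infty(\Omega_2)$ be real. We apply (\ref{carleman}) to $u_\eta$ with the weight $\varphi$, and then to $u$ with the weight $\varphi+\log m$:
$$\int(\Delta u)^2e^\varphi\geq16\kappa\int m|u_\eta|^2e^\varphi\geq16\kappa(\kappa-2)\int m^2u^2e^\varphi.$$
By the choice of $\kappa$, it follows that $\int m^2u^2e^\varphi\leq\int(\mathcal Lu)^2e^\varphi$. By duality, $\mathcal Lv=f$ has a solution on $\Omega_2$, linear in $f$, with
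\begin{equation}\label{L2}
\int v^2e^{-\varphi}\leq\int f^2m^{-2}e^{-\varphi}.
\end{equation}

To get pointwise bounds, we put $a_j=(n+1)e^{2\pi ij/n}$ and divide $\Omega_2$ into $n$ equal sectors $S_j$, with $S_j$ pointing towards $a_j$. Let $v_j$ be the solution whose right-hand side is $f$ on $S_j$ and $0$ elsewhere, for the weight $\varphi=\kappa\Phi-4\log|\eta-a_j|$. Then $e^{-\varphi}$ is comparable to $\tau^{-2\kappa}|\eta-a_j|^4$.

Write $d=1+n-|\eta|$. We have $\tau^2d\leq C$ and $\tau^4\leq Cm$, and $|\eta-a_j|\leq Cd$ on $S_j$. So the right-hand side of (\ref{L2}) is at most
$$C\|f\|^2\int_{S_j}\tau^{12}d^4\leq C\|f\|^2\int_{S_j}d^{-2}\leq C\|f\|^2.$$
Hence the $L^2$ norm of $v_j$ on $D(p,1)\cap\Omega_2$ is at most $C\|f\|\tau(p)^\kappa|p-a_j|^{-2}$. The sum $\sum_j|p-a_j|^{-2}$ is bounded independently of $p\in\Omega_2$ and of $n$. We define $Gf=\sum v_j$, and interior Schauder estimates give (\ref{inverse}).

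\subsection{Definition of $Y_n$}

Let $\cH(v)$ be $-\lambda^2$ times the mean curvature of $\exp_Z(v\nu)$, and write
$$\cH(v)=\cH(0)+\mathcal Lv+\mathcal N(v).$$
By (P1) and (P2), the metric induced by $Z$ is $\lambda^2$ times a metric that is flat up to $O(\delta\tau^{k-6})$. The same properties give $|\cH(0)|_0\leq C\delta\tau^{k-4}$, that is, $\|\cH(0)\|\leq C\delta$.

Near a point $p$, the immersion $Z$ has uniformly bounded geometry once lengths in $M$ are divided by $\tau(p)^2$. So, as long as $|v|_2$ and $|v'|_2$ are small compared with $\tau^2$,
\begin{equation}\label{nonlinear}
|\mathcal N(v)-\mathcal N(v')|_0\leq C\left(\delta\tau^{k-6}+\tau^{-2}(|v|_2+|v'|_2)\right)|v-v'|_2.
\end{equation}

Let $\vartheta$ be a fixed cutoff function of $|\omega|^2$, equal to $1$ on $\Omega_{5/4}$ and supported in $\Omega_{3/2}$. Consider the map
$$f\longmapsto-\vartheta\left(\cH(0)+\mathcal N(Gf)\right)$$
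on the ball $\|f\|\leq\sqrt\delta$. By (\ref{inverse}), (\ref{nonlinear}) and $\kappa\geq12$, its Lipschitz constant is at most $C\sqrt\delta$. Its value at $0$ has norm at most $C\delta$. So it has a fixed point $f$ when $n$ is large.

The function $v=Gf$ satisfies $\cH(v)=0$ on $\Omega_{5/4}$, where it is therefore smooth, and $|v|_2\leq C\sqrt\delta\,\tau^\kappa$. We define $Y_n$ as the restriction of $\exp_Z(v\nu)$ to $\overline\Omega_1$, which we identify with $\overline\dd$ by a dilation. In the coordinate $\zeta$, this dilation tends to the identity.

Since $|v|_2=o(\tau^2)$, the map $Y_n$ is a minimal immersion whose dilatation tends to $1$. On a compact subset of $\dd$, the $C^2$ norm of $v$ with respect to $\zeta$ is $O(\delta^{\kappa-4})$, and $Z-X$ is exponentially small. This gives {\em 3.a}). By (\ref{ansatz}), $Z$ is within $o(1)$ of $X$ for $t\leq-\delta$, and within $o(1)$ of $F(\theta,\omega^2)$ for $t\geq-\delta$. Since $|\omega|\leq1$ on $\overline\Omega_1$, with equality on the boundary, we get {\em 3.b}) and {\em 3.c}). This proves Lemma \ref{RH}.

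\section{Proof of Lemma \ref{concave}}\label{sec:concave}

We use the Allen--Cahn equation and its energy,
$$\epsilon^2\Delta u=u^3-u,\qquad E_\epsilon(u)=\int\left(\frac\epsilon2|\nabla u|^2+\frac{(1-u^2)^2}{4\epsilon}\right).$$
We need the following local result of Hutchinson and Tonegawa \cite{ht}, Tonegawa and Wickramasekera \cite{tw} and Guaraco \cite{guaraco}. {\em Let $u_k$ be solutions with $\epsilon_k\to0$, on open sets exhausting a three-manifold, with $|u_k|\leq1$, bounded energy and bounded Morse index. Then there is a smooth properly embedded minimal surface $\Sigma$ of finite area, possibly empty, such that a subsequence of $|u_k|$ tends to $1$ locally uniformly off $\Sigma$.} The mean concave domain $\Omega$ will keep $\Sigma$ from being empty, by an argument in the spirit of Amann's three solutions theorem \cite{amann}.

Let $d$ be the signed distance to $\partial\Omega$, positive outside. Choose $a>0$ with $\Delta d<0$ on the collar $\{|d|\leq2a\}$, and put $\Omega'=\{d\leq2a\}$. Let $v=-\tanh(d/(\sqrt2\epsilon))$ for $|d|\leq a$, cut off so that $v=\mp1$ for $\pm d\geq2a$. Up to an exponentially small error, $\epsilon^2\Delta v-v^3+v\geq3c\epsilon(1-v^2)$ for some $c>0$. Hence $w=v-c\epsilon$ satisfies
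$$\epsilon^2\Delta w-w^3+w\geq2c\epsilon-O(\epsilon^2)>0.$$
Thus $w$ is a strict subsolution and $-w$ is a strict supersolution. The sets $\mathcal U_+=\{u:u>w\}$ and $\mathcal U_-=\{u:u<-w\}$ are disjoint, because $w$ is positive somewhere.

Take a function $g$ without critical points on $\Omega'$. The path
$$u_s=-1+\tfrac12(1+v)\left(1+\tanh\frac{s-g}\epsilon\right)$$
runs from $\mathcal U_-$ to $\mathcal U_+$ as $s$ crosses a large interval. It equals $-1$ outside $\Omega'$, and $E_\epsilon(u_s)\leq C$ with $C$ independent of $s$ and $\epsilon$.

Let $K\supset\Omega'$ be a compact connected domain, and embed it isometrically in a closed three-manifold $M'$. On $\{u\in C^1(M'):|u|<2\}$ consider the ordinary differential equation
$$\dot u=-u+S(u),\qquad S(u)=(11-\epsilon^2\Delta)^{-1}(12u-u^3+f),$$
where $f$ is a small H\"older function. The map $S$ is smooth, compact and order preserving. So the flow exists for all positive times and preserves the open sets $\mathcal U_\pm$. Its orbits are precompact, and $E_\epsilon(u)-\epsilon^{-1}\int fu$ decreases strictly along the nonconstant ones.

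By the Sard--Smale theorem we may choose $f$ so that all the equilibria are nondegenerate, and then every orbit converges to one of them. The stable manifold of an equilibrium has codimension equal to its Morse index. So a small generic translate of the path $u_s$ misses the stable manifolds of all the equilibria of index at least two. By connectedness, some point of this path has an orbit that enters neither $\mathcal U_+$ nor $\mathcal U_-$. Its limit is an equilibrium of index at most one that lies in neither set.

Letting $f\to0$, we obtain a solution $u\notin\mathcal U_+\cup\mathcal U_-$ of the Allen--Cahn equation on $M'$, with index at most one and energy at most $C+1$. The maximum principle gives $|u|\leq1$. Since $w<-1$ outside $\Omega'$, it follows that
\begin{equation}\label{pinned}
\min_{\Omega'}u\leq1-c\epsilon,\qquad\max_{\Omega'}u\geq-1+c\epsilon.
\end{equation}

Now let $K$ exhaust $M$ and let $\epsilon\to0$. If the limit surface $\Sigma$ were empty, a subsequence would converge locally uniformly on $M$ to $1$ or to $-1$, say to $1$. Then $\epsilon^2\Delta(1-u)\geq1-u$ on a fixed neighborhood of $\Omega'$. By the maximum principle, $1-u$ would be exponentially small on $\Omega'$, contradicting (\ref{pinned}). This proves Lemma \ref{concave}, and completes the proof of Theorem \ref{main}.

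\end{document}
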